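\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\cro}{\operatorname{cr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\chidp}{\chi_{\mathrm{DP}}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}

\begin{document}

\title{Beyond the Albertson conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Albertson conjecture, recently proved by Sadhu, says that $K_r$ has the smallest crossing number among graphs of chromatic number $r$. We prove the same for the list chromatic number, and even for the DP-chromatic number, for every $r\ne5$. For $r=5$ this is false. The main tool is a new family of linear lower bounds on the crossing number. It also raises the asymptotic constant in the Crossing Lemma to $2/27$.
\end{abstract}

\maketitle

\section{Introduction}

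All graphs are finite and simple. We write $\cro(G)$ for the least number of crossings in a plane drawing of $G$, and $\chi(G)$ for the chromatic number. By the Four Color Theorem, a graph that needs five colors cannot be drawn with fewer crossings than $K_5$. Albertson proposed that complete graphs are extremal for any number of colors.

\begin{conj}\label{albertson}
Every graph $G$ with $\chi(G)\ge r$ satisfies $\cro(G)\ge\cro(K_r)$.
\end{conj}

Oporowski and Zhao \cite{oz} settled the case $r=6$. The range was extended to $r\le12$ by Albertson, Cranston and Fox \cite{acf}, to $r\le16$ by Bar\'at and T\'oth \cite{bt}, to $r\le18$ by Ackerman \cite{ack}, to $r\le24$ by Cranston \cite{cran}, and to $r\le29$ by Cao and Mehat \cite{cm}. Fox, Pach and Suk \cite{fps} used immersions to treat graphs with few vertices. Finally, Sadhu \cite{sadhu} gave a computer-assisted proof for all $r$. It relies on Gallai's join decomposition and on the removal of color classes, both of which are specific to ordinary colorings.

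We consider a more demanding kind of coloring, introduced by Dvo\v r\'ak and Postle \cite{dp}. A {\em cover} of $G$ gives every vertex its own set of colors, and gives every edge $uv$ a matching, possibly empty, between the colors of $u$ and those of $v$. A {\em coloring} selects one color at each vertex so that no two selected colors are matched. The {\em DP-chromatic number} $\chidp(G)$ is the least $k$ such that every cover with $k$ colors at each vertex has a coloring. Matching equal colors gives list coloring, so the list chromatic number $\chi_\ell$ satisfies $\chi\le\chi_\ell\le\chidp$.

Voigt \cite{voigt} found a planar graph with $\chi_\ell=5$, so the list version of Conjecture~\ref{albertson} fails for $r=5$. It holds for $r=6$, by Dvo\v r\'ak, Lidick\'y and \v Skrekovski \cite{dls} and by Campos and Havet \cite{ch}. We show that $r=5$ is the only exception.

\begin{thm}\label{main}
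Let $r\ne5$. If $\chidp(G)\ge r$, in particular if $\chi_\ell(G)\ge r$, then $\cro(G)\ge\cro(K_r)$. For $r\ge8$ the inequality is strict unless $G$ contains $K_r$.
\end{thm}

As in \cite{acf,bt}, we substitute an edge bound for critical graphs into a lower bound for the crossing number. The edge bound is known. The crossing bound is new, and it is strong enough that no computer is needed.

\begin{thm}\label{linear}
Let $s\ge2$ be an integer. Every graph $G$ with $n\ge s+1$ vertices and $m$ edges satisfies
\[
\cro(G)\ge\binom s2\left(m-(s+1)n+\binom{s+2}2\right).
\]
\end{thm}

For $s=2$ this is the bound $m-3n+6$ from Euler's formula. For $G=K_{2s+1}$ and $G=K_{2s+2}$ it is the lower bound in the Harary--Hill conjecture, which was recently proved by OpenAI \cite{openai}; see the expositions by Balko \cite{balko} and by Schaefer and \v Stefankovi\v c \cite{ss}. Our proof extends their polynomial method from complete graphs to arbitrary graphs.

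It is natural to ask whether minimum degree $r-1$ alone forces $\cro(K_r)$ crossings. In general it does not, and we can give the exact answer.

\begin{thm}\label{degree}
The smallest crossing number of a graph with average degree at least $d$ is
\[
\begin{cases}
\frac1{64}(d+2)d(d-2)(d-4)&\text{if $d\ge6$ is even,}\\[2pt]
\frac1{64}(d+3)(d-1)(d-3)^2&\text{if $d\ge13$ is odd.}
\end{cases}
\]
It is attained by a $d$-regular graph, and it is less than $\cro(K_{d+1})$.
\end{thm}

Section 2 collects the facts on colorings that we use. Section 3 proves Theorem~\ref{linear} and derives the improved Crossing Lemma. Theorems~\ref{main} and~\ref{degree} are proved in Sections 4 and 5.

Throughout, $n$ and $m$ count the vertices and edges of $G$, and $B_j=\binom j2$. A drawing is {\em good} if its edges are simple polygonal arcs, adjacent edges do not cross, two edges cross at most once, and no three edges cross at one point. Every graph has a good drawing with $\cro(G)$ crossings.

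\section{Color-critical graphs}

Call $G$ {\em DP-$r$-critical} if it has a cover with $r-1$ colors at each vertex for which $G$ has no coloring but every proper subgraph has one. Every graph with $\chidp\ge r$ has such a subgraph. In a DP-$r$-critical graph all degrees are at least $r-1$, so the {\em excess}
\[
\xi=2m-(r-1)n
\]
is nonnegative.

Let $\Delta_r$ be the following family of graphs. Take disjoint copies of $K_r-ab$ and $K_{r-1}$, and join every vertex of $K_{r-1}$ to exactly one of $a$ and $b$, using both. Bernshteyn and Kostochka extended Dirac's edge bound, with its case of equality, to DP-colorings.

\begin{lemma}[\cite{bk}]\label{dirac}
Let $r\ge4$, and let $G$ be DP-$r$-critical. If $G$ contains no $K_r$ and $G\notin\Delta_r$, then $\xi>r-3$.
\end{lemma}

In a graph of $\Delta_r$, there is a path $ayy'b$ with $y,y'$ in the $K_{r-1}$. Together with $K_r-ab$ it forms a subdivision of $K_r$. Deleting $y$ from the $K_{r-1}$ leaves a $K_{r-2}$ that shares no edge with this subdivision. For $r\ge7$ that $K_{r-2}$ is not planar, so the crossing number exceeds $\cro(K_r)$. This gives the form in which we use the lemma.

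\begin{cor}\label{excess}
Let $r\ge7$, and let $G$ be a DP-$r$-critical graph containing no $K_r$. Then $\cro(G)>\cro(K_r)$ or $\xi\ge r-2$.
\end{cor}

For $r=6$ we need Thomassen's extension theorem \cite{thom}. Dvo\v r\'ak and Postle \cite{dp} observed that its proof applies to covers without change.

\begin{lemma}[\cite{thom,dp}]\label{thomassen}
Let $G$ be a plane graph with a cover. Let $R$ be empty, or a vertex of the outer face, or the two ends of an edge of the outer face. Suppose that the other vertices of the outer face have at least three colors, and all remaining vertices have at least five. Then every coloring of $R$ extends to $G$.
\end{lemma}

\begin{cor}\label{short}
Let $G$ be a plane graph bounded by a cycle of length at most four, with a cover in which every inner vertex has five colors. Then every coloring of the subgraph induced by the outer vertices extends to $G$.
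\end{cor}

\begin{proof}
Keep two consecutive outer vertices as $R$. Delete the other outer vertices and the colors that they forbid. An inner vertex that loses a color loses at most two, and it now lies on the outer face. Apply Lemma~\ref{thomassen}.
\end{proof}

\section{The crossing number}

Earlier work on Conjecture~\ref{albertson} used a short list of inequalities that are linear in $m$ and $n$. We need one of them, for $r=8$ only. Pach, Radoi\v ci\'c, Tardos and T\'oth \cite{prtt} showed that, for $n\ge3$,
\begin{equation}\label{prtt}
\cro(G)\ge\tfrac73m-\tfrac{25}3(n-2).
\end{equation}
Put
\[
Z(2s+1)=B_s^2,\qquad Z(2s+2)=B_sB_{s+1}.
\]
The classical drawings of complete graphs \cite{hh} give $\cro(K_r)\le Z(r)$, and Theorem~\ref{linear} will give equality.

Several ideas in the proof of Theorem~\ref{linear} come from OpenAI's argument, as presented in \cite{balko,ss}. These are the labeling of vertices by numbers, the evaluation of symmetric polynomials at crossings, the bilinear form that saves a factor of two, the analysis at a single vertex, and the descent by division. That argument in turn builds on Tutte's signed crossings \cite{tutte}.

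Completeness is used there to produce circulations from Lagrange weights and to isolate one vertex. We replace the Lagrange weights by the stresses of a rigidity matroid on the moment curve; for such matroids see \cite{kalai,cs}. A general graph may have too few stresses to isolate a vertex. We show that this failure is measured by the motions of the graph, and that each motion is paid for by an additional stress.

We begin with two lemmas on polynomials. Let $R_j$ be the space of real polynomials in $y$ of degree at most $j$. Let $P_j$ be the space of real symmetric polynomials in two variables, of degree at most $j$ in each, so that $\dim P_j=B_{j+2}$. For a real number $y$ define $L_y\in P_1$ by
\[
L_y(\alpha,\beta)=(\alpha-y)(\beta-y).
\]
Since $L_y$ is quadratic in $y$, the formula
\[
(\Theta\Lambda)(p)(y)=\Lambda(L_yp)(y)
\]
defines a linear map $\Theta\colon\Hom(P_{j+1},R_i)\to\Hom(P_j,R_{i+2})$.

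\begin{lemma}\label{theta}
If $0\le i\le j$, then $\Theta$ is injective.
\end{lemma}

\begin{proof}
Suppose that $\Theta\Lambda=0$. For $f,g\in R_{j+1}$ put
\[
M(f,g)=\Lambda\bigl(f(\alpha)g(\beta)+g(\alpha)f(\beta)\bigr)\in R_i .
\]
If $f$ and $g$ both vanish at a real number $y$, then the argument of $\Lambda$ lies in $L_yP_j$, so $M(f,g)$ vanishes at $y$. Apply this to $f-f(y)$ and $g-g(y)$. We obtain the polynomial identity
\[
M(f,g)=f\lambda(g)+g\lambda(f),\qquad\text{where }\lambda(g)=M(1,g)-\tfrac12\,gM(1,1).
\]
Take $h=y^{j+1}$. As $M(h,h)=2h\lambda(h)$ has degree at most $j$, we have $\lambda(h)=0$. Then $M(h,g)=h\lambda(g)$ gives $\lambda(g)=0$ for every $g$, for the same reason. Thus $M=0$. The arguments of $\Lambda$ above span $P_{j+1}$, so $\Lambda=0$.
\end{proof}

\begin{lemma}\label{local}
Let $s\ge2$ and $d\ge s+1$, and let $u,v_1,\dots,v_d$ be distinct real numbers. Let $g_1,\dots,g_d\in R_{s-2}$ satisfy $\sum_jv_j^ig_j=0$ for $0\le i\le s$. For $q\in R_{s-1}$ put
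\[
\sigma_q(i)=(u-v_i)\sum_{j<i}(v_j-v_i)\,q(v_j)\,g_j(v_i).
\]
Suppose that for every such $q$ there is $F_q\in R_s$ with $F_q(v_i)=\sigma_q(i)$ for all $i$. Then every $g_j$ is zero.
\end{lemma}

\begin{proof}
The sum defining $\sigma_q(i)$ vanishes when it is extended over all $j$, and its term $j=i$ is zero. So we may also sum over $j>i$, with a change of sign. For $0\le h\le s-1$ let
\[
q_h(y)=\prod_{j\le h}(y-v_j)\prod_{j>d-s+1+h}(y-v_j)\in R_{s-1}.
\]
Then $\sigma_{q_h}(i)=0$ for $i\le h+1$ and for $i\ge d-s+1+h$. These are $s+1$ distinct indices, so $F_{q_h}=0$. The $q_h$ form a basis of $R_{s-1}$, because $q_h$ vanishes at $v_1,\dots,v_h$ but not at $v_{h+1}$. Hence $\sigma_q(i)=0$ for all $q$ and $i$.

Suppose that $g_a$ is the first nonzero polynomial. By the Vandermonde determinant, at least $s+2$ of the $g_j$ are nonzero, so $a+s+1\le d$. For $a<i\le a+s-1$, take $q=\prod_{a<j<i}(y-v_j)$. Then $\sigma_q(i)$ is a nonzero multiple of $g_a(v_i)$. So $g_a$ has $s-1$ roots, a contradiction.
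\end{proof}

\begin{proof}[Proof of Theorem~\ref{linear}]
For $n=s+1$ the right-hand side is at most zero. Deleting a vertex of degree at most $s+1$ does not decrease it. By induction we may therefore assume that all degrees are at least $s+2$.

Fix a good drawing with $X=\cro(G)$ crossings, and direct the edges arbitrarily. Identify the vertices with distinct real numbers, unrelated to their positions. For a symmetric polynomial $p$ and an edge $e=uv$, write $p(e)=p(u,v)$. Thus $L_w(e)=0$ exactly when $w$ is an end of $e$. Suppose for a contradiction that
\begin{equation}\label{assume}
X<B_s\bigl(m-(s+1)n+B_{s+2}\bigr).
\end{equation}

\smallskip\noindent{\bf 1. Stresses and motions.}
A {\em chain} $c$ assigns values $c_{uv}=-c_{vu}$ to the two directions of every edge. It is a {\em $j$-stress} if
\[
\sum_{v\in N(u)}v^ic_{uv}=0\qquad\text{for every vertex $u$ and }0\le i\le j.
\]
A $0$-stress is a circulation. If $c$ is a $j$-stress and $p\in P_j$, then the chain $pc$, with values $p(e)c_e$, is a circulation.

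To a family $(A_u)_{u\in V(G)}$ of polynomials in $R_s$, associate the chain with values $A_v(u)-A_u(v)$. The real $s$-stresses form the orthogonal complement of the image of this linear map. Call the members of its kernel {\em motions}. Every $A\in P_s$ gives a {\em trivial} motion $A_u(y)=A(u,y)$. Since $n\ge s+1$, the trivial motions form a space of dimension $B_{s+2}$. Let $\mu$ be its codimension in the space of motions. Then the real $s$-stresses form a space of dimension $m-(s+1)n+B_{s+2}+\mu$.

Let $\mathcal S$ be the space of $s$-stresses $z$ whose values $z_e(x,y)$ are polynomials in $P_{s-2}$. It is the tensor product of the space of real $s$-stresses with $P_{s-2}$, so
\begin{equation}\label{dimS}
\dim\mathcal S=B_s\bigl(m-(s+1)n+B_{s+2}+\mu\bigr).
\end{equation}
Let $\mathcal N$ consist of those $z\in\mathcal S$ for which $z_e(f)=0$ whenever $e$ and $f$ cross.

\smallskip\noindent{\bf 2. Winding numbers.}
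A real circulation $c$ determines a function on the regions of the drawing. This function is zero on the unbounded region, and it increases by $c_e$ when we step over a directed edge $e$ from right to left. For the unit flow along a cycle it is the winding number, and the general case follows by linearity.

At each vertex $u$, mark one of the angles between consecutive edges, and let $W_u[c]$ be the value of the function there. Order the neighbors of $u$ counterclockwise, starting from the marked angle, and denote this order by $<_u$. For crossing edges put $\varepsilon(e,f)=1$ if $f$ passes from the right of $e$ to its left, and $\varepsilon(e,f)=-1$ otherwise.

Let $f$ be an edge, traversed from $u$ to $v$, and suppose that $c$ vanishes on all edges at $v$. Walk from the marked angle at $u$ counterclockwise to $f$, along the right side of $f$, and around $v$ to its marked angle. This gives
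\begin{equation}\label{walk}
W_v[c]-W_u[c]=\sum_{w<_uv}c_{uw}+\sum_{e\text{ crosses }f}\varepsilon(e,f)\,c_e .
\end{equation}

For $z\in\mathcal S$ and $p\in P_s$, write $W_u(p;x,y)=W_u[p\,z(x,y)]$. This is linear in $z$ and in $p$, and as a function of $(x,y)$ it lies in $P_{s-2}$. Define $D_u\in\Hom(P_{s-1},R_{s-2})$ and $A_u=\Theta D_u\in\Hom(P_{s-2},R_s)$ by
\[
D_u(p)(y)=W_u(L_up;u,y),\qquad A_u(p)(y)=W_u(L_uL_yp;u,y).
\]
For $f=uv$ put $C(e,f)=L_u(e)L_v(e)$, which is nonzero when $e$ and $f$ are disjoint. If $p\in P_{s-2}$, then the circulation $L_uL_vp\,z(u,v)$ vanishes on all edges at $u$ and at $v$. So \eqref{walk} becomes
\begin{equation}\label{motion}
A_v(p)(u)-A_u(p)(v)=\sum_{e\text{ crosses }f}\varepsilon(e,f)\,C(e,f)\,z_e(f)\,p(e).
\end{equation}

\smallskip\noindent{\bf 3. The crossings impose at most $X$ conditions.}
Multiply \eqref{motion} by $\omega_f$, where $\omega$ is a real $s$-stress, and sum over all edges $f$. The left-hand sides add up to zero by Step 1. The products $z'_f=\omega_fp$ span $\mathcal S$. Hence
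\[
\sum_{(e,f)}\varepsilon(e,f)\,C(e,f)\,z_e(f)\,z'_f(e)=0\qquad\text{for all }z,z'\in\mathcal S,
\]
where the sum runs over the $2X$ ordered pairs of crossing edges.

On the space of real functions on these pairs, the bilinear form
\[
\langle F,F'\rangle=\sum_{(e,f)}\varepsilon(e,f)\,C(e,f)\,F(e,f)\,F'(f,e)
\]
is nondegenerate. The image of the evaluation map $z\mapsto(z_e(f))$ is orthogonal to itself, so it has dimension at most $X$. The kernel of this map is $\mathcal N$. By \eqref{assume} and \eqref{dimS},
\begin{equation}\label{dimN}
\dim\mathcal N\ge\dim\mathcal S-X>B_s\mu .
\end{equation}

\smallskip\noindent{\bf 4. The motions impose at most $B_s\mu$ conditions.}
Call a family of vectors $(F_u)_{u\in V(G)}$ {\em tame} if $F_u=\sum_{i=0}^su^iF^{(i)}$ for some vectors $F^{(i)}$ independent of $u$. Linear maps preserve tameness. By applying a left inverse, we see that a family is tame whenever its image under a fixed injective linear map is tame. Call $z\in\mathcal S$ tame if its family $(D_u)$ is tame.

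If $z\in\mathcal N$, then \eqref{motion} shows that $(A_u(p))_u$ is a motion for every $p\in P_{s-2}$. Requiring all these motions to be trivial imposes at most $B_s\mu$ linear conditions on $z$. By \eqref{dimN}, some nonzero $z\in\mathcal N$ satisfies them. Its family $(A_u)$ is tame. Since $A_u=\Theta D_u$, Lemma~\ref{theta} with $i=j=s-2$ shows that $z$ is tame.

From now on, let $z$ be a nonzero tame element of $\mathcal N$ for which $\max_e\deg_xz_e$ is as small as possible.

\smallskip\noindent{\bf 5. Divisibility.}
Fix a vertex $u$, with neighbors $v_1<_u\dots<_uv_d$, and put $g_j(y)=z_{uv_j}(u,y)$. Given $q\in R_{s-1}$, let $p(\alpha,\beta)=q(\alpha)+q(\beta)-q(u)$. Then $p\in P_{s-1}$ and $p(u,y)=q(y)$.

For $v=v_i$, the circulation $L_vp\,z(u,v)$ vanishes on the edges at $v$. Since $z\in\mathcal N$, it also vanishes on the edges crossing $uv$. So \eqref{walk} reads
\[
D_v(p)(u)-W_u(L_vp;u,v)=(u-v_i)\sum_{j<i}(v_j-v_i)\,q(v_j)\,g_j(v_i).
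\]
Both terms on the left are given by polynomials in $v$ of degree at most $s$. For the first this is tameness. For the second, $L_v$ contributes degree $2$ and the last argument contributes degree at most $s-2$. By Lemma~\ref{local}, every $g_j$ is zero.

Thus $x-u$ divides $z_{uv}(x,y)$ for every edge $uv$. By symmetry, so do $y-u$, $x-v$ and $y-v$. As $z\ne0$, we have $s\ge4$, and
\[
z_e(x,y)=L_x(e)L_y(e)\,z'_e(x,y)
\]
for a nonzero chain $z'$ with values in $P_{s-4}$.

\smallskip\noindent{\bf 6. Descent.}
We show that $z'$ is again a tame element of $\mathcal N$. This contradicts the choice of $z$ and finishes the proof.

Fix $u$, and put $M_i=\sum_{v\in N(u)}v^i(v-x)z'_{uv}$. After we cancel $(u-x)(u-y)$, the stress equations for $z$ say that $M_{i+1}=yM_i$ for $0\le i\le s$. So $M_{s+1}=y^{s+1}M_0$. Since $\deg_yM_{s+1}\le s-4$, we get $M_0=\dots=M_{s+1}=0$. In other words, the sums $M'_i=\sum_{v\in N(u)}v^iz'_{uv}$ satisfy $M'_{i+1}=xM'_i$ for $0\le i\le s+1$. The same degree argument gives $M'_0=\dots=M'_{s+2}=0$. Hence $z'$ is an $(s+2)$-stress. Crossing edges are disjoint, so $z'\in\mathcal N$.

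Define $W'_u$ and $D'_u$ from $z'$ as in Step 2. Now $W'_u(p;x,y)\in P_{s-4}$ is defined for all $p\in P_{s+2}$, and $D'_u\in\Hom(P_{s+1},R_{s-4})$. Also
\[
W_u(p;x,y)=W'_u(L_xL_yp;x,y)\qquad\text{for }p\in P_s.
\]
Put $E_u=\Theta\Theta D'_u\in\Hom(P_{s-1},R_s)$, so that $E_u(p)(y)=W'_u(L_uL_y^2p;u,y)$.

For an edge $uv$ and $p\in P_{s-1}$, the circulation $L_uL_v^2p\,z'(u,v)$ vanishes on the edges at $u$, on the edges at $v$, and on the edges crossing $uv$. By \eqref{walk},
\[
E_u(p)(v)=W'_v(L_uL_v^2p;v,u)=W_v(L_vp;v,u)=D_v(p)(u).
\]
Since $z$ is tame, $D_v(p)(y)=H_p(v,y)$ for a polynomial $H_p$ of degree at most $s$ in each variable. The polynomials $E_u(p)(y)$ and $H_p(y,u)$ in $y$ agree at all neighbors of $u$. There are more than $s$ neighbors, so the two polynomials are equal. Hence $(E_u)$ is tame.

By Lemma~\ref{theta}, with $(i,j)=(s-4,s)$ and $(i,j)=(s-2,s-1)$, both maps $\Theta$ in the definition of $E_u$ are injective. So $(D'_u)$ is tame, and so is its restriction to $P_{s-1}$. That is, $z'$ is tame.
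\end{proof}

The Crossing Lemma states that $\cro(G)\ge cm^3/n^2$ once $m/n$ is large enough. B\"ungener and Kaufmann \cite{buk} obtained $c=1/27.48$, and we know of no previous bound with $c\ge1/27$. Theorem~\ref{linear} allows every $c<2/27=1/13.5$.

\begin{cor}\label{crossinglemma}
If $m>3n$, then $\displaystyle\cro(G)\ge\frac2{27}\,\frac{(m-3n)^3}{n^2}$.
\end{cor}

\begin{proof}
Let $t=m/n-3$ and $s=1+\lceil2t/3\rceil$. Then $3\le s+1<2t/3+3<n$. Moreover, $B_s\ge\frac12(2t/3)^2$ and $m-(s+1)n\ge tn/3$. Apply Theorem~\ref{linear}.
\end{proof}

\section{Proof of Theorem \ref{main}}

We first rewrite Theorem~\ref{linear} in terms of $\xi=2m-(r-1)n$. Let $G$ be any graph with $n\ge r\ge7$. If $r=2s+1$, then $m-sn=\xi/2$ and $B_{s-1}B_{s+1}=Z(r)-B_s$. With parameter $s-1$, the theorem gives
\begin{equation}\label{odd}
\cro(G)\ge Z(r)-B_s+\tfrac12B_{s-1}\,\xi .
\end{equation}
If $r=2s+2$, then $m-sn=(n+\xi)/2$ and $B_{s-1}B_{s+2}=Z(r)-(s^2-1)$. The parameters $s$ and $s-1$ give, respectively,
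\begin{align}
\cro(G)&\ge Z(r)+\tfrac12B_s\bigl(\xi-(n-r)\bigr),\label{even1}\\
\cro(G)&\ge Z(r)-(s^2-1)+\tfrac12B_{s-1}\bigl(\xi+(n-r)\bigr).\label{even2}
\end{align}

Theorem~\ref{main} is trivial for $r\le4$. For $r\ge7$, we may assume that $G$ is DP-$r$-critical and contains no $K_r$. By Corollary~\ref{excess}, we may also assume that $\xi\ge r-2$.

\medskip
1. Let $r=2s+1\ge7$. The excess is even, so $\xi\ge2s$. By \eqref{odd},
\[
\cro(G)\ge Z(r)+\tfrac12s(s-1)(s-3).
\]
This is at least $Z(r)$, and it is larger for $r\ge9$.

\medskip
2. Let $r=2s+2\ge10$. If $n-r<\xi$, then \eqref{even1} gives $\cro(G)>Z(r)$. Otherwise $\xi+(n-r)\ge4s$, and \eqref{even2} gives
\[
\cro(G)\ge Z(r)+(s-1)(s^2-3s-1)>Z(r).
\]

\medskip
3. Let $r=8$, so that $Z(r)=18$ and $\xi\ge6$. If $n\ge19$, then $\cro(G)\ge m-3n+6=6+(n+\xi)/2>18$. If $n\le18$, then \eqref{prtt} gives $\cro(G)\ge(100+7\xi-n)/6>18$.

\medskip
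4. Let $r=6$, so that $Z(r)=3$. We must color a graph drawn with at most two crossings, from any cover with five colors at each vertex. We follow the plan that Dvo\v r\'ak, Lidick\'y and \v Skrekovski \cite{dls} used for lists: replace one crossing by a precolored triangle, and color a shortest path to the other crossing. Call a cycle {\em clean} if none of its edges is crossed.

\begin{lemma}\label{onecrossing}
Let $G$ have a good drawing with at most one crossing, and let $T$ be a clean triangle. If every vertex outside $T$ has five colors, then every coloring of $T$ extends to $G$.
\end{lemma}

\begin{proof}
Take a counterexample with the fewest vertices. By Corollary~\ref{short}, applied to both sides of $T$, there is a crossing, say of $v_1v_3$ and $v_2v_4$. Draw or redraw the edges of the cycle $Q=v_1v_2v_3v_4$ closely along these two edges, giving any new edge the empty matching. Then $Q$ is clean, and it bounds a disc containing only its two diagonals.

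The side of $T$ without the crossing can be colored by Corollary~\ref{short}. By minimality it contains no vertex, and we take it to be the outer face. Minimality also gives the following facts.

\begin{itemize}
\item[(a)] Every vertex outside $T$ has degree at least five. Otherwise we color it last.
\item[(b)] Every clean triangle other than $T$ bounds a face. Otherwise we first color $G$ without the vertices inside it, and then use it as the precolored triangle for its inside.
\item[(c)] If the inside of a clean $4$-cycle has no crossing once the chords of the cycle are erased, then it contains no vertex. Otherwise we color the inner vertices last, by Corollary~\ref{short}.
\item[(d)] No vertex $p\notin Q$ is adjacent to two opposite vertices of $Q$. Indeed, a triangle $pv_1v_3$ would have one of $v_2,v_4$ inside it, say $v_2$. The cycle $pv_1v_4v_3$ would then violate (c).
\end{itemize}

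Let $S$ be a connected set of vertices that meets $T$ and contains two consecutive vertices of $Q$. Then $G-S$ is plane, and all neighbors of $S$ lie on its outer face. By Lemma~\ref{thomassen} with $R=T\setminus S$, it suffices to color $S$, compatibly with $T$, so that every vertex outside $S\cup T$ keeps three colors not forbidden by $S$.

Let $k$ be the distance from $T$ to $Q$. If $k=0$, take for $S$ two consecutive vertices of $Q$, at least one of them in $T$. So let $k\ge1$. Take a shortest path $p_0\dots p_k$ from $T$ to $Q$, with $p_k=v_1$, and put $p=p_{k-1}$. If possible, choose the path so that $p$ has two neighbors in $Q$. The set $S$ will consist of this path and one of $v_2,v_4$.

We color $S$ one vertex at a time. When $x$ is to be colored, call a vertex outside $S\cup T$ {\em threatened} if it is adjacent to $x$ and to at least two colored vertices of $S$. If no vertex is threatened, any admissible color of $x$ will do. If exactly one vertex is threatened and $x$ has four admissible colors, then one of these is matched to none of three chosen remaining colors of that vertex, and we use it.

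The vertex $p_1$ threatens no vertex and has an admissible color. For $i\ge2$, the vertex $p_i$ has four admissible colors, and a vertex that it threatens is adjacent to $p_{i-2}$, $p_{i-1}$ and $p_i$. Two such vertices would give $p_{i-1}$ degree four by (b), contrary to (a). So the path can be colored.

\smallskip
{\em Case 1: $p$ has two neighbors in $Q$.} By (d), we may call them $v_1$ and $v_2$. Add $v_2$ to $S$. By (b), the only common neighbors of $v_1$ and $v_2$ are $p$, $v_3$ and $v_4$. Neither $v_3$ nor $v_4$ is adjacent to any of $p_0,\dots,p_{k-1}$. So $v_2$ can threaten a vertex only if $k\ge2$ and that vertex is adjacent to $p_{k-2}$, $p$ and $v_2$. If there is no such vertex, we are done, since $v_2$ has at most four colored neighbors. The same holds with $v_1$ and $v_2$ interchanged.

We may thus assume that $p_{k-2}$ and $p$ have common neighbors $u_1$ and $u_2$, adjacent to $v_1$ and $v_2$, respectively. By (b), the neighbors of $p$ are exactly $p_{k-2},u_1,v_1,v_2,u_2$. In this situation, color the path only up to $p_{k-2}$. All five colors of $v_1$ are admissible, and one of them leaves $p$ with four colors. Use it, and then color $v_2$. Neither step threatens a vertex. Now color $G-S$ by Lemma~\ref{thomassen}. Finally color $p$, which had three colors left and only two further neighbors.

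\smallskip
{\em Case 2: no vertex at distance $k-1$ from $T$ has two neighbors in $Q$.} Consider adding $w\in\{v_2,v_4\}$ to $S$. Its only neighbor on the path is $v_1$. A vertex threatened by $w$ is of one of two types:
\begin{itemize}
\item[(i)] it is adjacent to $p$, $v_1$ and $w$;
\item[(ii)] $k\ge2$, and it is adjacent to $p_{k-2}$, $p$ and $w$.
\end{itemize}
A vertex of type (i) is not in $Q$, so by (b) there is at most one. For $k\ge2$, let $U_w$ be the set of vertices of type (ii). For $k=1$, let $U_w$ be the set of neighbors of $w$ in $T$. The sets $U_{v_2}$ and $U_{v_4}$ are disjoint and consist of neighbors of $p$. Together they have at most two elements, by (b) when $k\ge2$. If some $U_w$ is empty, then $w$ has four admissible colors and threatens at most one vertex, and we are done.

Otherwise $U_{v_2}=\{u\}$ and $U_{v_4}=\{u'\}$. The edge $pv_1$ and the paths $puv_2v_1$ and $pu'v_4v_1$ divide the plane into three regions. The crossing lies in the region whose boundary consists of the two paths. At least one of the other two regions is bounded, say the one with boundary $puv_2v_1$. By (c), it contains no vertex. A vertex of type (i) for $v_2$ would form a face with the edge $v_1v_2$, and it differs from $p$ and $u$, so it would lie in this region. Hence there is none. If $k\ge2$, then $v_2$ has four admissible colors and threatens only $u$. If $k=1$, then $v_2$ has an admissible color and threatens no vertex. In both cases we are done.
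\end{proof}

Now take a good drawing of $G$ with at most two crossings. By Lemma~\ref{thomassen}, we may assume that some edges $xx'$ and $yy'$ cross. Name their ends so that the arcs from $x$ and from $y$ to this crossing contain no other crossing. Color $x$ and $y$ compatibly.

Turn the crossing into a new vertex $v$ with a single color. Match this color only to the color of $x'$ forbidden by $x$ and to the color of $y'$ forbidden by $y$, if these exist. Draw or redraw the edge $xy$ along $xvy$, with the empty matching if it is new. Lemma~\ref{onecrossing} applies with $T=xyv$, and the resulting coloring restricts to a coloring of $G$. Theorem~\ref{main} is proved. \hfill$\Box$

\section{Proof of Theorem \ref{degree}}

Put $r=d+1$. The two values in the theorem both equal $Z(r)-B_s$, where $s=\lfloor d/2\rfloor$. If $G$ has average degree at least $d$, then $n\ge r$ and $\xi\ge0$.

For $d=2s$, the lower bound follows from \eqref{odd}. Let $d=2s+1$ with $s\ge6$. The number $n-r-\xi$ is even. If it is at most $2$, then \eqref{even1} gives $\cro(G)\ge Z(r)-B_s$. Otherwise $n-r\ge4$, and \eqref{even2} gives
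\[
\cro(G)\ge Z(r)-3(s-1)\ge Z(r)-B_s .
\]

For the upper bound we use the antipodal drawings of Mohar \cite{mohar}. Take a generic convex $k$-gon in a plane tangent to the unit sphere. Project its vertices centrally to points $u_1,\dots,u_k$ of the sphere, in cyclic order. Join every two nonantipodal points among $\pm u_1,\dots,\pm u_k$ by the shorter great-circle arc. The resulting graph is $(2k-2)$-regular.

The four edges spanned by $\pm u_i,\pm u_j$ form a great circle. Two such circles give two crossings if they have no index in common, and none otherwise. So there are $B_kB_{k-2}$ crossings. For $k=s+1$ this number is $B_s^2-B_s$, which settles the case $d=2s$.

For $d=2s+1$, take $k=s+2$ and delete the perfect matching formed by the edges $e_i$ from $u_{i+1}$ to $-u_i$, with indices modulo $k$. The great circle containing $e_i$ carries $2B_s$ crossings. By convexity, none of them lies on the edge $u_iu_{i+1}$ or on its antipode. The other two edges of this circle are antipodal to each other, so $e_i$ carries exactly $B_s$ crossings.

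No two edges $e_i$ cross. Indeed, their parts in the hemisphere of the polygon project to the rays that extend the sides of the polygon forward, and these rays are disjoint. Their parts in the opposite hemisphere project to the backward extensions, which are disjoint as well. What remains is a $d$-regular graph drawn with
\[
B_{s+2}B_s-(s+2)B_s=Z(r)-B_s
\]
crossings. \hfill$\Box$

\section*{Remarks}

1. For ordinary colorings, we can say asymptotically how many more crossings are needed when $K_r$ is absent.

\begin{cor}
The smallest crossing number of a graph with $\chi\ge r$ and no $K_r$ is $\cro(K_r)+(\frac18+o(1))r^3$.
\end{cor}

\begin{proof}
Pass to a minimal subgraph with chromatic number $r$. Kostochka and Stiebitz \cite{ks} proved that, for $r\ge4$, such a graph has $\xi\ge2r-6$ unless it is $K_r$ or lies in an explicit family. Every member of that family contains two disjoint copies of $K_{r-1}$ (see \cite[Section 2]{bt}), so it has at least $2Z(r-1)=(2-o(1))Z(r)$ crossings. If $\xi\ge2r-6$, then \eqref{odd} or \eqref{even2} gives the lower bound.

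Conversely, the join of $K_{r-3}$ and $C_5$ has chromatic number $r$ and contains no $K_r$. It has $r+2$ vertices, so its crossing number is at most $Z(r+2)=Z(r)+(\frac18+o(1))r^3$.
\end{proof}

\smallskip
2. Some small cases remain. We have not determined the graphs that give equality in Theorem~\ref{main} for $r=6$ and $r=7$. Theorem~\ref{degree} omits $d=7,9,11$; for $d\le5$ the minimum is zero.

\smallskip
3. Theorem~\ref{linear} is exact for complete graphs and for the graphs of Section 5, but we do not claim that it is asymptotically optimal for sparser graphs. The best asymptotic constant in the Crossing Lemma is at most $8/(9\pi^2)\approx0.090$; see \cite{cssw}. Corollary~\ref{crossinglemma} shows that it is at least $2/27\approx0.074$.

\end{document}
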